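\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\pk}{pk}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\bP}{\mathbb P}

\begin{document}
\title{Flexibility and rigidity of hyperbolic approximate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cordes, Hartnick and Toni\'c proved that non-elementary hyperbolic approximate groups of asymptotic dimension $1$ are quasi-isometric to groups, and left the higher-dimensional case open. We show that the statement fails in every dimension $n\geq 2$: there is a continuum of quasi-isometry types of hyperbolic approximate groups of asymptotic dimension $n$ which contain no locally compact group.

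We also show that such examples can only exist if the Gromov boundary is disconnected by at most two points. In all other cases a hyperbolic approximate group is a finite extension of a uniform approximate lattice in a hyperbolic locally compact group. Applied to groups, our theorem shows that the abstract commensurator of a rigid hyperbolic group acts on the boundary by uniformly quasi-M\"obius maps.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this article is to compare the quasi-isometry (QI) types of hyperbolic approximate groups with those of groups. We first recall the problem, then state our results, and finally relate them to earlier work. Our terminology is that of \cite{CHT}.

\subsection{The problem}

An \emph{approximate subgroup} of a group is a symmetric subset $\Lambda\ni e$ such that $\Lambda^2\subset\Lambda F$ for a finite set $F$. The group it generates is denoted $\Lambda^\infty$. A countable approximate group $(\Lambda,\Lambda^\infty)$ is \emph{hyperbolic} if $\Lambda$, with the restriction of a proper left-invariant metric on $\Lambda^\infty$, is coarsely equivalent to a proper geodesic hyperbolic space. Such a space is called an \emph{apogee}. It is unique up to quasi-isometry and determines the QI type and the boundary $\partial\Lambda$ of $\Lambda$.

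\begin{remark}[The one-dimensional case]
By \cite[Thm.~8.1]{CHT}, a non-elementary hyperbolic approximate group of asymptotic dimension $1$ is quasi-isometric to a free group. The same book poses the problem whether every hyperbolic approximate group is quasi-isometric to a hyperbolic group.
\end{remark}

\subsection{Main results}

Our first theorem solves this problem negatively in all remaining dimensions.

\begin{theorem}[Flexibility]\label{Flex}
For every $n\geq2$ there are a finitely presented group $\Gamma$ and non-elementary hyperbolic approximate groups $(\Lambda_\alpha,\Gamma)$, $\alpha\in[1,\infty)$, with the following properties.
\begin{enumerate}[(i)]
\item $\asdim\Lambda_\alpha=n$, and $\partial\Lambda_\alpha$ is connected and has no cut point.
\item If $\alpha\neq\beta$, then $\Lambda_\alpha$ and $\Lambda_\beta$ are not quasi-isometric.
\item If $\alpha$ is irrational, then $\Lambda_\alpha$ is not quasi-isometric to any metric space whose isometry group acts coboundedly. In particular, it is not quasi-isometric to any compactly generated locally compact group.
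\end{enumerate}
\end{theorem}

The boundaries of these examples are disconnected by pairs of points. Our second theorem shows that this cannot be avoided. We say that a space has \emph{no cut pairs} if it is infinite and the complement of every set of at most two points is connected.

\begin{theorem}[Rigidity]\label{Rigid}
Let $(\Lambda,\Lambda^\infty)$ be a hyperbolic approximate group whose boundary has no cut pairs. Let $\Gamma$ be a countable group which contains and commensurates $\Lambda$, for example $\Gamma=\Lambda^\infty$. Then the closure $G$ of the image of $\Gamma$ in $\Homeo(\partial\Lambda)$ is a hyperbolic locally compact group. Moreover, $\Lambda\to G$ is a quasi-isometry, and $(\Lambda,\Lambda^\infty)$ is a finite extension of a uniform approximate lattice in $G$.
\end{theorem}

By Theorem \ref{Flex}, one cannot replace ``no cut pairs'' by ``connected without cut points''. We record two consequences.

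\begin{corollary}[Commensurators and distortion]\label{Comm}
In the situation of Theorem \ref{Rigid}, $\Gamma$ acts on $\partial\Lambda$ by uniformly quasi-M\"obius maps. If $\Gamma$ is finitely generated, then $\Lambda$ is undistorted in $\Gamma$. In particular, if $H$ is a hyperbolic group whose boundary has no cut pairs, then its abstract commensurator acts on $\partial H$ by uniformly quasi-M\"obius maps.
\end{corollary}

\begin{corollary}[Manifold boundaries]\label{Mfd}
A hyperbolic approximate group whose boundary is a connected manifold of dimension $d\in\{2,3\}$ is quasi-isometric to a hyperbolic group. The same holds for $d\geq4$ if the Hilbert--Smith conjecture holds in dimension $d$, as is asserted in the preprint \cite{OAI}.
\end{corollary}

\begin{remark}[What remains open]
The group $G$ in Theorem \ref{Rigid} can be totally disconnected and non-discrete. We do not know whether it is always quasi-isometric to a finitely generated group.
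\end{remark}

\subsection{Earlier work}

\begin{remark}[On flexibility]
The parameter $\alpha$ is a stretch factor in the sense of Cashen and Martin \cite{CM}, who used such invariants for groups with two-ended splittings. We detect it through rigidity theorems of Schwartz \cite{Sch} and Bourdon--Pajot \cite{BP}. The new point is that approximate groups realize irrational stretch factors. The ambient group is modelled on flip graph manifolds.
\end{remark}

\begin{remark}[On rigidity]
Bj\"orklund and Hartnick \cite{BH} proved QI rigidity for approximate groups in higher rank. For groups, Theorem \ref{Rigid} extends the finiteness of $\mathrm{Out}(H)$ for rigid hyperbolic groups, due to Paulin, Rips, Bestvina--Feighn and Bowditch (see \cite{Pau,BF,Bow}). Local cut points were found in the fibres of hyperbolic bundles in \cite{LMM,BHLM}.

Counting in a source and a target space and comparing the results is the method of Lazarovich \cite{Laz}, who builds on work of Delzant. Lazarovich, Krishna M~S and Mj \cite{LKM} study the \emph{average} distortion of commensurators of hyperbolic groups. Proposition \ref{Average} below is an average bound, and we claim no priority for it when $\Lambda$ is a group. We are not aware of an earlier proof of the \emph{uniform} bound, even for groups.

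Several steps adapt classical arguments: the Bestvina--Mess proof of local connectedness \cite{BM}, the Courant--Lebesgue lemma, farthest-point orderings of finite sets, the construction of Haar measure, and the maximum principle for random walks.
\end{remark}

Theorem \ref{Rigid} is proved in Sections \ref{SecB}--\ref{SecU}, and Theorem \ref{Flex} in Section \ref{SecF}.

\section{The boundary action}\label{SecB}

In this section we fix our setting and collect the properties of the boundary which we need.

\begin{notation}[General setting]
Let $(\Lambda,\Lambda^\infty)$ be a hyperbolic approximate group with infinite boundary $Z$. Let $\Gamma\supset\Lambda$ be a countable group commensurating $\Lambda$. Thus every finite product of copies of $\Lambda$ and finite subsets of $\Gamma$ is covered by finitely many left translates of $\Lambda$.

By \cite[\S3.3]{CHT} there is a finite symmetric set $F_0\ni e$ with the following property: joining $y,y'\in\Lambda$ whenever $y^{-1}y'\in F_0$ yields an apogee $(X,d)$. This is a hyperbolic graph of bounded valence.

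For $x\in\Gamma$ let $\bar x\in\Lambda$ be a nearest point to $x$ for a proper left-invariant metric on $\Gamma$. Each $L_g\colon y\mapsto\overline{gy}$ is a coarse equivalence of $X$, hence a quasi-isometry. These maps induce an action of $\Gamma$ on $Z$. For fixed $k$, the maps $L_g$ with $g\in\Lambda^k$ have uniform QI constants.

Fix $\theta\in(0,1)$ and visual metrics $\rho_x\asymp\theta^{(\cdot|\cdot)_x}$ on $Z$, with constants independent of $x\in\Lambda$. Open $\rho_x$-balls are denoted $B_x(z,r)$. For $x\in\Lambda^k$ the subscript $x$ stands for $\bar x$. Metric notions without subscript refer to $\rho:=\rho_e$.

Let $T$ be the space of triples of distinct points of $Z$, and $T_\eta$ the compact set of triples with mutual distances $\geq\eta$. The letters $C,c$ denote positive constants which never depend on varying elements of $\Gamma$.
\end{notation}

\begin{remark}[Basic properties]
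Let $k\in\mathbb N$.
\begin{enumerate}[(B1)]
\item For $x\in\Lambda^k$, the map $x\colon(Z,\rho)\to(Z,\rho_x)$ and its inverse are H\"older with uniform constants. The fibres of $x\mapsto\bar x$ on $\Lambda^k$ have bounded cardinality.
\item For compact $T'\subset T$, only finitely many $\lambda\in\Lambda^k$ satisfy $\lambda T'\cap T'\neq\emptyset$. Applying this to $\Lambda^{2k}$ shows that $|\{\lambda\in\Lambda^k:\lambda\tau\in T_\eta\}|$ is bounded independently of $\tau\in T$. Moreover $T=\Lambda T_{\eta_0}$ for some $\eta_0>0$. We fix $\tau_0\in T_{\eta_0}$.
\item If $y_j\in\Lambda$ converge to $z\in Z$ and $P\subset Z$ is finite, then $y_jP$ converges to $z$ after omitting at most one point for each $j$.
\item There is $\eta_1>0$ with the following property. For $a\in Z$ and $0<r\leq\diam Z$ there is $\lambda\in\Lambda$ with $r\leq C\theta^{d(e,\lambda)}$ such that $\rho(\lambda^{-1}u,\lambda^{-1}v)\geq\eta_1$ whenever $\rho(u,a)\leq r$ and $\rho(u,v)\geq r/2$.
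\end{enumerate}
Indeed, uniform quasi-isometries distort Gromov products affinely and coarsely preserve centres of ideal triangles. This gives (B1) and (B2). In (B3), the set $y_jP$ is uniformly separated for $\rho_{y_j}$, so $(u|e)_{y_j}$ is bounded for all but at most one $u\in y_jP$. In (B4), take $\lambda$ on a ray from $e$ to $a$ at distance about $\log_\theta r$. It is uniformly close to a geodesic from $u$ to $v$, and (B1) applies.
\end{remark}

\begin{lemma}[Absence of fixpoints]\label{NoFix}
If $Z$ contains a non-degenerate continuum, then $\Lambda$ fixes no point of $Z$.
\end{lemma}
\begin{proof}
Suppose that $\Lambda$ fixes $\xi$, and choose a non-degenerate continuum $\sigma\not\ni\xi$. At least $c\theta^{-n}$ vertices $\lambda$ at distance $n$ from $e$ lie on rays from $e$ to $\sigma$. For each of them $e$ is uniformly close to $[\lambda,\xi)$. Applying $L_{\lambda^{-1}}$ shows that $\lambda^{-1}$ is uniformly close to $[e,\xi)$ and that $d(e,\lambda^{-1})\leq Cn$. There are only $O(n)$ such vertices, a contradiction.
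\end{proof}

From now until the end of Section \ref{SecU} we assume that $Z$ has no cut pairs.

\begin{lemma}[Avoiding two balls]\label{Avoid}
For every $r>0$ there is $r'\in(0,r)$ with the following property. For $x\in\Lambda$ and $z_1,z_2\in Z$, any two points outside $B_x(z_1,r)\cup B_x(z_2,r)$ are joined by a path outside $B_x(z_1,r')\cup B_x(z_2,r')$.
\end{lemma}
\begin{proof}
We first show that $Z$ is locally path-connected. Let $0<\rho(a,b)\leq\diam Z/4$. Choose $z$ with $\rho(a,z)\geq\diam Z/2$, and $\lambda\in\Lambda$ with $\lambda^{-1}(a,b,z)\in T_{\eta_0}$. The expression
\[
\frac{\rho_x(u,u')\rho_x(a,z)\rho_x(b,z)}{\rho_x(a,b)\rho_x(u,z)\rho_x(u',z)}
\]
is independent of $x$ up to a bounded factor. Comparing $x=e$ and $x=\lambda$ gives
\[
\frac{\rho(u,u')}{\rho(a,b)}\leq C\frac{\rho_\lambda(u,u')}{\rho_\lambda(u,z)\rho_\lambda(u',z)}.
\]
By (B1) there are constants $c,p$ such that the right side is at most $1/2$ whenever $v=\lambda^{-1}u$, $v'=\lambda^{-1}u'$ and $z'=\lambda^{-1}z$ satisfy $\rho(v,v')<c\rho(v,z')^p$.

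Since $Z\setminus\{z'\}$ is connected, $\lambda^{-1}a$ and $\lambda^{-1}b$ are joined by a finite chain of such steps. The condition is open and $T_{\eta_0}$ is compact, so the number of steps is uniformly bounded. Hence $a$ and $b$ are joined by a chain of boundedly many steps of size at most $\rho(a,b)/2$. Iterating, we obtain a path from $a$ to $b$ of diameter at most $C\rho(a,b)$.

Each $Z\setminus\{z_1,z_2\}$ is therefore path-connected. The case $x=e$ of the lemma follows by compactness and local path-connectedness, and the general case by (B1).
\end{proof}

\section{The energy of a double coset}\label{SecE}

We now attach an energy to subsets of $\Gamma$ and estimate it on sets $\Lambda\gamma\Lambda$. We do so once along sets $\Lambda h$ and once along sets $g\Lambda$. The second estimate has an arbitrarily small error term, which the first allows us to absorb.

\begin{definition}[Energy]
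Fix a five-point set $S_0\subset Z$ and put $S:=F_0S_0$. A \emph{core} of a finite set is a subset omitting at most two points. For $g\in\Gamma$ let $J(g)>0$ be the least diameter of a core of $gS$. Fix $Q\geq1$ with $\sum_{\lambda\in\Lambda}\theta^{Qd(e,\lambda)}<\infty$. The \emph{energy} of $D\subset\Gamma$ is
\[
E(D):=\sum_{g\in D}J(g)^Q.
\]
\end{definition}

\begin{remark}[Drift along paths]
Fix $g\in\Gamma$. For $y\in\Lambda$ choose a core of $gyS$ of diameter $J(gy)$ and a point $f(y)$ in it. If $y,y'$ are adjacent, then both cores contain at least three points of $gyS_0$, so they meet. Together with (B3) this gives
\begin{equation}\label{Drift}
\rho(f(y),f(y'))\leq J(gy)+J(gy'),\qquad \rho(f(y_0),gz)\leq2\sum_{j\geq0}J(gy_j)
\end{equation}
for every geodesic ray $(y_j)$ with endpoint $z$.
\end{remark}

\begin{lemma}[First estimate]\label{First}
There is $\eta>0$ such that for all $h\in\Gamma$,
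\[
E(\Lambda^3h)\leq C\,|\{g\in\Lambda h: J(g)\geq\eta\}|<\infty.
\]
\end{lemma}
\begin{proof}
Let $g\in\Lambda^3h$ and $r:=J(g)$. Let $a$ be a point in a core of $gS$ of diameter $r$, and let $\lambda$ be as in (B4). Every core of $gS$ meets this core in some point $u$, and contains a point $v$ with $\rho(u,v)\geq r/2$. Hence $J(\lambda^{-1}g)\geq\eta_1$.

Choose a finite set $F$ with $\Lambda^4\subset F\Lambda$, and write $\lambda^{-1}g=sg'$ with $s\in F$ and $g'\in\Lambda h$. The elements of $F$ are uniformly continuous, so $J(g')\geq\eta$ for a constant $\eta>0$. As $g=\lambda sg'$ and $J(g)\leq C\theta^{d(e,\lambda)}$, the total energy of all $g$ leading to a given $g'$ is bounded. Finiteness follows from (B3) applied to $hS$.
\end{proof}

We fix this $\eta$. For $x\in\Lambda$ and $z\in Z$ put $\cH_x(z,n):=\{y\in\Lambda:(y|z)_x\geq n\}$.

\begin{lemma}[Length--area lemma]\label{LA}
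For $A,\varepsilon>0$ and $n_0\in\mathbb N$ there is $\delta>0$ with the following property. If $g\in\Gamma$, $x\in\Lambda$, $z\in Z$ and $E(g\cH_x(z,n_0))\leq A$, then
\[
\diam gB_x(z,\delta)\leq\varepsilon\qquad\text{or}\qquad\diam g\bigl(Z\setminus B_x(z,\theta^{n_0})\bigr)\leq\varepsilon.
\]
\end{lemma}
\begin{proof}
Let $(y_j)$ be a ray from $x$ to $z$ and put $V_n:=\{y\in\Lambda:|(y|z)_x-n|\leq C_0\}$. For a large constant $C_0$ the following holds. If $\theta^{n+1}\leq\rho_x(u,z)\leq\theta^n$ and $(u_j)$ is a ray from $x$ to $u$, then $u_j\in V_n$ for $j\geq n$, and $u_n$ is joined to $y_n$ by a path in $V_n$ of length at most $C_0$.

Let $\kappa>0$. Every vertex lies in at most $2C_0+1$ of the sets $V_n$. Hence $E(gV_n)\leq\kappa^Q$ for some $n$ with $n_0+C_0\leq n\leq n_1$, where $n_1$ depends only on $A,\kappa,n_0$.

For $t\in[\theta^{n+1},\theta^n]$ put $\Sigma_t:=\{u\in Z:\rho_x(u,z)=t\}$. Let $W_t\subset V_n$ be the set of vertices at distance $\geq n$ from $x$ on rays from $x$ to $\Sigma_t$. For a given $y$, the $t$ with $y\in W_t$ lie in an interval of length $C\theta^{d(x,y)}$. Thus
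\[
\int_{\theta^{n+1}}^{\theta^n}\sum_{y\in W_t}\theta^{-(d(x,y)-n)/2}J(gy)^Q\,dt\leq C\theta^n\kappa^Q.
\]
So for some $t$ we have $J(gy)\leq C\kappa\,\theta^{(d(x,y)-n)/(2Q)}$ for all $y\in W_t$. By \eqref{Drift}, $g\Sigma_t\subset B(w,C\kappa)$ with $w:=f(y_n)$.

Choose $\kappa$ so small that, by Lemma \ref{Avoid}, any two points outside $B(w,\varepsilon/2)$ are joined by a path outside $B(w,C\kappa)$. Then $g$ maps one of the sets $\{\rho_x(\cdot,z)<t\}$ and $\{\rho_x(\cdot,z)>t\}$ into $B(w,\varepsilon/2)$. Take $\delta:=\theta^{n_1+1}$.
\end{proof}

\begin{lemma}[Few branch points]\label{Branch}
For $r>0$ there are $n_0$ with $\theta^{n_0}\leq r$ and a constant $C(r)$ with the following property. Let $m$ be a finite measure on $\Lambda$ and $A>0$. Call $x\in\Lambda$ \emph{heavy} if there are $z_1,z_2,z_3\in Z$ at mutual $\rho_x$-distances $\geq r$ with $m(\cH_x(z_i,n_0))>A$ for each $i$. Then there are at most $C(r)\,m(\Lambda)/A$ heavy vertices.
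\end{lemma}
\begin{proof}
We claim that for a finite set $P\subset\Lambda$, the centres of the triangles $(e,y,y')$ with $y,y'\in P$ are uniformly close to a set of at most $2|P|$ vertices. Gromov products in the proof of the claim are based at $e$, and $\Delta$ is a hyperbolicity constant.

Enumerate $P$ by choosing $p_j$ among the remaining points so as to minimize $t_j:=\max_{i<j}(p_i|p_j)$, with $t_1:=0$. Then $(t_j)$ is non-decreasing. Let $q_j\in[e,p_j]$ be at distance $\lfloor t_j\rfloor$ from $e$.

Given distinct $y,y'\in P$, put $s:=(y|y')$, $s':=s+3\Delta+1$ and $P':=\{p_j:t_j\leq s'\}$. By the choice of the enumeration, there is $p_i\in P'$ with $p_i=y$ or $(p_i|y)>s'$. Choose $p_j\in P'$ in the same way for $y'$. Hyperbolicity gives $i\neq j$, say $i<j$, and $(p_i|p_j)\geq s-2\Delta$. Hence $s-2\Delta\leq t_j\leq s'$, so $q_j$ is uniformly close to the centre of $(e,y,y')$. The set $P\cup\{q_j\}_j$ proves the claim.

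For $n_0$ large in terms of $r$, a heavy vertex $x$ is at distance bounded in terms of $r$ from the centre of any triangle $(y_1,y_2,y_3)$ with $y_i\in\cH_x(z_i,n_0)$. This centre is uniformly close to that of one of the triangles $(e,y_i,y_j)$.

Now include each $y\in\Lambda$ in a random set $P$ independently with probability $\min\{1,2m(y)/A\}$. The expected size of $P$ is at most $2m(\Lambda)/A$. For a heavy vertex, $P$ meets all three sets $\cH_x(z_i,n_0)$ with probability at least $1-3\exp(-2)>1/2$. The lemma follows from the claim by taking expectations.
\end{proof}

\begin{lemma}[Second estimate]\label{Second}
For every $A>0$ there is a finite set $\Omega_A\subset Z$ with the following property. If $E(g\Lambda)<\infty$, then all but at most $CE(g\Lambda)/A$ of the elements $h\in g\Lambda^3$ with $J(h)\geq\eta$ map some triple from $\Omega_A$ into $T_{\eta/4}$. Here $C$ is independent of $A$.
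\end{lemma}
\begin{proof}
By (B1) there is $r>0$ such that $xS$ is $2r$-separated for $\rho_x$ for all $x\in\Lambda^3$. Let $r'$ be as in Lemma \ref{Avoid}. Apply Lemma \ref{Branch} to $r'$ and $m(V):=E(gV)$. Let $\delta$ be given by Lemma \ref{LA} for $A$, $n_0$ and $\varepsilon:=\eta/8$. By (B1) we can choose $\Omega_A$ such that $x\Omega_A$ meets every ball $B_x(z,\delta)$, for all $x\in\Lambda^3$.

It suffices to treat $h=gx$ with $x\in\Lambda^3$, $J(h)\geq\eta$ and $\bar x$ not heavy. The points $z$ with $m(\cH_x(z,n_0))>A$ then lie in two balls $B_x(z_1,r')$ and $B_x(z_2,r')$. Each ball $B_x(z_i,r)$ contains at most one point of $xS$. Hence there are $a,b\in xS$ outside both of these larger balls with $\rho(ga,gb)\geq\eta$. Join $a$ to $b$ by a path $\sigma$ outside the smaller balls.

For $z\in\sigma$ the second alternative of Lemma \ref{LA} fails, since $Z\setminus B_x(z,\theta^{n_0})$ contains a core of $xS$. So every point of $g\sigma$ is within $\eta/8$ of $h\Omega_A$. The path $g\sigma$ contains three points at mutual distances $\geq\eta/2$, which proves the lemma.
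\end{proof}

\begin{notation}[Double cosets]\label{DC}
For $\gamma\in\Gamma$ let $N(\gamma)$ be the largest number of pairwise disjoint sets $g\Lambda$ with $g\in\Lambda\gamma$. It is at most the number of left translates of $\Lambda$ needed to cover $\Lambda\gamma$, hence finite. Put $D:=\Lambda\gamma\Lambda$. For a maximal family $(g_i)$, the sets $g_i\Lambda\subset D$ are disjoint and the sets $g_i\Lambda^3$ cover $D$. Taking inverses, we also find $N(\gamma^{-1})$ elements $h_j\in\gamma\Lambda$ such that the sets $\Lambda h_j\subset D$ are disjoint and the sets $\Lambda^3h_j$ cover $D$.
\end{notation}

\begin{proposition}[Average bound]\label{Average}
For all $\gamma\in\Gamma$ we have $E(\Lambda\gamma\Lambda)\leq CN(\gamma^{-1})$.
\end{proposition}
\begin{proof}
Put $D^*:=\{g\in D:J(g)\geq\eta\}$. Lemma \ref{First}, applied to the $h_j$, shows that $E(D)<\infty$ and $E(D)\leq C_1|D^*|$. By (B2), at most $C|\Omega_A|^3$ elements of $\Lambda^3h_j$ map a triple from $\Omega_A$ into $T_{\eta/4}$. Lemma \ref{Second}, applied to the $g_i$, therefore gives
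\[
|D^*|\leq\frac{C_2}{A}E(D)+C|\Omega_A|^3N(\gamma^{-1}).
\]
Choose $A:=2C_1C_2$.
\end{proof}

\section{From average bounds to uniform bounds}\label{SecU}

Call a subset of $\Gamma$ \emph{precompact} if its image in $\Homeo(Z)$ is relatively compact. Finite sets are precompact, and so are products and inverses of precompact sets. In this section we show that $\Gamma=K\Lambda$ for a precompact set $K$. We first show that most of each double coset lies in such a set, and then remove the exceptions by a maximum principle.

\subsection{Tightness}

Call $u\in\Gamma$ \emph{normalized} if $uT_{\eta_0}\cap T_{\eta_0}\neq\emptyset$. This condition is invariant under inversion. By (B2), applied to $g^{-1}\tau_0$, every set $g\Lambda$ contains a normalized element.

\begin{lemma}[Equicontinuity]\label{Equi}
For $M>0$ there are a modulus of continuity $\omega_M$ and a constant $C(M)$ such that:
\begin{enumerate}[(i)]
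\item if $E(g\Lambda)\leq M$, then every normalized element of $g\Lambda^3$ has modulus $\omega_M$;
\item every set $\Lambda^3h$ contains at most $C(M)$ elements with modulus $\omega_M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $x\in\Lambda^3$, and let $\tau$ and $gx\tau$ lie in $T_{\eta_0}$. By (B1) there is a constant $n_0$ such that every ball $B_x(z,\theta^{n_0})$ contains at most one point of $x\tau$. For $\varepsilon<\eta_0$ the second alternative of Lemma \ref{LA} is thus impossible. The first alternative and (B1) give the modulus.

(ii) Choose a finite set $\Omega\subset Z$ so dense that every homeomorphism with modulus $\omega_M$ maps it to an $\eta_0/4$-dense set. Such a homeomorphism maps a triple from $\Omega$ into $T_{\eta_0/2}$. Now apply (B2).
\end{proof}

\begin{proposition}[Tightness]\label{Tight}
For $\varepsilon>0$ there is a precompact set $K$ such that for all $\gamma\in\Gamma$, the set $\Lambda\gamma\setminus K\Lambda$ is covered by at most $\varepsilon N(\gamma)$ left translates of $\Lambda^2$.
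\end{proposition}
\begin{proof}
Let $(g_i)$ be any family in $\Lambda\gamma$ such that the sets $g_i\Lambda$ are disjoint. Let $u_i\in g_i\Lambda$ be normalized, and let $(h_j)$ be as in Notation \ref{DC}. By Proposition \ref{Average}, at most $CN(\gamma^{-1})/M$ indices satisfy $E(g_i\Lambda)>M$. For the other indices $u_i$ has modulus $\omega_M$, and at most $C(M)$ of these $u_i$ lie in a given set $\Lambda^3h_j$. Taking $M=1$ yields $N(\gamma)\leq CN(\gamma^{-1})$. By symmetry, also $N(\gamma^{-1})\leq CN(\gamma)$.

By Proposition \ref{Average} for $\gamma^{-1}$, at most $CN(\gamma)/M'$ indices $j$ satisfy $E(h_j^{-1}\Lambda)>M'$. If $u_i\in\Lambda^3h_j$ for any other $j$, then $u_i^{-1}$ has modulus $\omega_{M'}$.

Let $K$ be the set of all $u\in\Gamma$ such that $u$ has modulus $\omega_M$ and $u^{-1}$ has modulus $\omega_{M'}$. It is precompact by Arzel\`a--Ascoli. We have shown that $g_i\in K\Lambda$ for all but at most
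\[
C\Bigl(\frac1M+\frac{C(M)}{M'}\Bigr)N(\gamma)
\]
indices. Choose first $M$ and then $M'$ so that this is at most $\varepsilon N(\gamma)$. Finally, apply this to a maximal family $(g_i)$ in $\Lambda\gamma\setminus K\Lambda$. The sets $g_i\Lambda^2$ form the desired cover.
\end{proof}

\subsection{A substitute for Haar measure}

\begin{lemma}[Equidistributed measures]\label{Haar}
For every non-empty finite $\cF\subset\Gamma$ there is a finitely supported probability measure $\nu_\cF$ on $\Lambda$ such that
\[
\nu_\cF\{\lambda:\lambda\gamma\in h\Lambda^2\}\leq C/N(\gamma)\qquad(\gamma\in\cF,\ h\in\Gamma),
\]
where $C$ is independent of $\cF$.
\end{lemma}
\begin{proof}
Put $U:=\bigcap_{\gamma\in\cF}\gamma\Lambda^2\gamma^{-1}$. For $V\subset\Gamma$ let $\pk(V)$ be the supremum of the sizes of sets $P\subset V$ with $P^{-1}P\cap U\subset\{e\}$. This function is monotone, subadditive and left-invariant. For each $\gamma\in\cF$, finitely many left translates of $\gamma\Lambda\gamma^{-1}$ cover $\Lambda$. A common refinement of these covers shows that $\pk(\Lambda)<\infty$. Let $\nu_\cF$ be uniform on a set $P\subset\Lambda$ realizing $\pk(\Lambda)$.

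Let $V:=\{\lambda\in\Lambda:\lambda\gamma\in h\Lambda^2\}$ and suppose that $v\in V$. Then $V':=v^{-1}V$ lies in $\Lambda^2\cap\gamma\Lambda^4\gamma^{-1}$. Take a maximal family $\lambda_1,\dots,\lambda_k\in\Lambda$ such that the sets $\lambda_i\gamma\Lambda^6$ are disjoint. The sets $\lambda_i\gamma\Lambda^{12}$ cover $\Lambda\gamma$, so $N(\gamma)\leq Ck$. The sets $\lambda_iV'U$ are disjoint and $\lambda_iV'\subset\Lambda^3$. Hence
\[
k\pk(V)\leq\pk(\Lambda^3)\leq C\pk(\Lambda).
\]
Since $\nu_\cF(V)\leq\pk(V)/\pk(\Lambda)$, the lemma follows.
\end{proof}

\begin{construction}[Random walks]
Enumerate $\Gamma=\{\gamma_1,\gamma_2,\dots\}$ and put $\Theta_n:=\Lambda\cup\{\gamma_1,\dots,\gamma_n\}$. Choose finite sets $\cF_n$ with $\Theta_n^{n+1}\subset\cF_n\Lambda$, and define
\[
\mu_n:=\sum_{i=1}^n2^{-i-1}\delta_{\gamma_i}+\bigl(\tfrac12+2^{-n-1}\bigr)\nu_{\cF_n}.
\]
Let $s_1,s_2,\dots$ be independent with law $\mu_n$, and put $w_j:=s_1\cdots s_j$. We sample each step by first choosing a summand of $\mu_n$. A step drawn from the last summand is called a \emph{Haar step}.
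\end{construction}

\begin{lemma}[Tightness of the walks]\label{Walk}
For $\varepsilon>0$ there is a precompact set $K_\varepsilon$ such that $\bP(\lambda w_j\notin K_\varepsilon\Lambda)\leq\varepsilon$ for all $n$, all $j\leq n$ and all $\lambda\in\Lambda$.
\end{lemma}
\begin{proof}
Choose $k$, independently of $n$, such that the following holds with probability at least $1-\varepsilon/2$: the first Haar step occurs at a time $l\leq k$, and all earlier steps lie in $\{\gamma_1,\dots,\gamma_k\}$. We work on this event, and condition on $l$ and on all steps other than $s_l$. If $j<l$, then $\lambda w_j\in\cF_k\Lambda$.

Otherwise $\lambda w_j=hs_l\gamma\lambda'$, where $h\Lambda\subset\cF_k\Lambda$, $\gamma\in\cF_n$ and $\lambda'\in\Lambda$ are fixed, and $s_l$ has law $\nu_{\cF_n}$. Let $K$ be given by Proposition \ref{Tight} for some $\varepsilon'>0$. By Lemma \ref{Haar}, the probability that $s^{-1}hs_l\gamma\in\Lambda\gamma\setminus K\Lambda$ for some $s\in\cF_k$ is at most $C|\cF_k|\varepsilon'$. We choose $\varepsilon'$ so that this is at most $\varepsilon/2$.

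There is always some $s\in\cF_k$ with $s^{-1}hs_l\in\Lambda$. Outside the exceptional event we thus have $\lambda w_j\in\cF_kK\Lambda^2$. Finally, $\Lambda^2\subset F\Lambda$ for a finite set $F$, so $K_\varepsilon:=\cF_k\cup\cF_kKF$ works.
\end{proof}

\subsection{The maximum principle}

\begin{proposition}[Uniform bound]\label{Uniform}
There is a precompact set $K$ with $\Gamma=K\Lambda$.
\end{proposition}
\begin{proof}
Using the walk with law $\mu_n$, define
\[
\Phi_n(x):=\frac1n\sum_{j=1}^n\bP(xw_j\in K_{1/2}\Lambda)\qquad(x\in\Gamma).
\]

We claim that there is a precompact set $L$, independent of $n$, such that $\Phi_n(x)>1/4$ implies $x\in L\Lambda$. By (B2) we can write $x=x_0\lambda$ with $\lambda\in\Lambda$ and $x_0^{-1}\tau_0\in T_{\eta_0}$. By Lemma \ref{Walk} there are $j$ and an outcome with $\lambda w_j\in K_{1/4}\Lambda$ and $x_0\lambda w_j\in K_{1/2}\Lambda$. Thus $x_0=k'vk^{-1}$ with $k'\in K_{1/2}$, $k\in K_{1/4}$ and $v\in\Lambda^2$. The element $v$ maps $k^{-1}x_0^{-1}\tau_0$ to $k'^{-1}\tau_0$, and both triples lie in a fixed compact subset of $T$. By (B2), $v$ lies in a fixed finite set. This proves the claim.

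Put $M_n:=\sup\Phi_n\geq\Phi_n(e)\geq1/2$, and choose $x_n$ with $\Phi_n(x_n)\geq M_n-1/n$. The sum $\sum_s\mu_n(s)\Phi_n(xs)$ differs from $\Phi_n(x)$ by at most $1/n$. Hence
\[
\sum_s\mu_n(s)\bigl(M_n-\Phi_n(x_ns)\bigr)\leq2/n.
\]
All terms are non-negative, so $\Phi_n(x_n\gamma_i)\geq M_n-2^{i+2}/n$ for $n\geq i$. By the claim, each $\gamma\in\Gamma$ satisfies $x_n\gamma\in L\Lambda$ for all sufficiently large $n$.

Now let $\gamma\in\Gamma$ and choose a finite set $F\ni e$ with $\Lambda\gamma\subset F\Lambda$. Fix $n$ with $x_nF\subset L\Lambda$, and write $x_n=l\lambda$ with $l\in L$ and $\lambda\in\Lambda$. Since $\lambda^{-1}\gamma\in F\Lambda$, we get
\[
\gamma\in\lambda F\Lambda=l^{-1}x_nF\Lambda\subset L^{-1}L\Lambda^2.
\]
As $\Lambda^2$ is covered by finitely many left translates of $\Lambda$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Rigid}]
We denote subsets of $\Gamma$ and their images in $\Homeo(Z)$ by the same letters. By (B2), every compact subset of $\Homeo(Z)$ contains the images of only finitely many elements of each $\Lambda^k$. Hence $\overline K\Lambda$ is closed, and $G=\overline K\Lambda$ by Proposition \ref{Uniform}.

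For compact $T'\subset T$, (B2) now shows that $\{g\in G:gT'\cap T'\neq\emptyset\}$ is compact. This set is an identity neighbourhood if $T'$ has non-empty interior. So $G$ is locally compact and second countable, and it is generated by $\overline K\cup F_0$.

The image of $\Lambda$ is uniformly discrete and $G=\Lambda\overline K^{-1}$, so it is a uniform approximate lattice. The kernel meets each $\Lambda^k$ in a finite set. Finally, a subset of $\Lambda^2$ has bounded image in $G$ if and only if it is finite. Thus $X\to G$ is a coarse equivalence of large-scale geodesic spaces, hence a quasi-isometry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Comm}]
The quasi-isometry $X\to G$ conjugates each $L_g$ to a map at finite distance from a left translation. So $\Gamma$ acts on $Z$ by boundary values of uniform quasi-isometries, and these are uniformly quasi-M\"obius. If $\Gamma$ is finitely generated, then $X\to\Gamma\to G$ is a composition of Lipschitz maps and a quasi-isometry. Hence $X\to\Gamma$ is a quasi-isometric embedding. For the last statement, let $\Gamma$ be the abstract commensurator of $H$, which is countable. Let $\Lambda$ be the image of $H$ in $\Gamma$, which is a quotient of $H$ by a finite subgroup.
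\end{proof}

\begin{proof}[Proof of Corollary \ref{Mfd}]
Theorem \ref{Rigid} applies, and $G$ acts faithfully on a connected manifold. The Hilbert--Smith conjecture asserts that $G$ is then a Lie group, and it is known for $d\leq3$ (see \cite{Par}). By Lemma \ref{NoFix}, $G$ fixes no boundary point. By \cite[\S5]{CCMT}, a non-elementary hyperbolic locally compact group without boundary fixpoints has a compact normal subgroup whose quotient is either totally disconnected or a virtually connected simple Lie group of rank one. In the first case our quotient is discrete, being a Lie group. In the second case it contains a uniform lattice.
\end{proof}

\section{Approximate groups with irrational stretch}\label{SecF}

In this final section we prove Theorem \ref{Flex}. We construct the approximate groups, identify an apogee for each of them, and then study its quasi-isometries.

\begin{notation}[Building blocks]
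Fix $n\geq2$. We choose a proper CAT$(-1)$ space $Y$, a torsion-free group $H$ acting geometrically on $Y$, and a non-zero homomorphism $\psi\colon H\to\mathbb R$.

For $n\geq3$ let $Y=\mathbb H^n$, and let $H$ be a torsion-free uniform lattice with positive first Betti number \cite{Mil}. For $n=2$ let $Y$ be Bourdon's right-angled building $I_{5,3}$, whose boundary is a Menger curve \cite{Bou}. The graph product of five copies of $\mathbb Z/3$ over a pentagon acts geometrically on $Y$ and surjects onto $\mathbb Z/3*\mathbb Z/3$. So a torsion-free subgroup $H$ of finite index surjects onto a non-trivial free group. In all cases $\partial Y$ has dimension $n-1$ and no cut pairs.

Take a shortest closed geodesic in $Y/H$ on which $\psi$ does not vanish. It is embedded, since otherwise it would split into two shorter loops, one of them with $\psi\neq0$. We call its lifts \emph{lines}. They form a locally finite family, are at distance at least some $\varepsilon_0>0$ from each other, and have no common endpoints. Fix a line $\ell$ with stabilizer $\langle a\rangle$. Rescale $Y$ and $\psi$ so that $a\ell(t)=\ell(t+1)$ and $\psi(a)=1$.
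\end{notation}

\begin{remark}[Rigidity of the building blocks]\label{Pattern}
Every quasi-isometry of $Y$ which permutes the lines up to uniformly bounded distance is at bounded distance from an isometry. For $n\geq3$ this is Schwartz' pattern rigidity theorem \cite{Sch}. For $n=2$ it holds for all quasi-isometries by \cite{BP}.

If an isometry permutes the lines and translates along $\ell$, then its translation length is rational. Indeed, such isometries preserve the set of feet on $\ell$ of the lines closest to $\ell$. This set is non-empty and locally finite, so the translations form a discrete subgroup of $\mathbb R$ containing $1$.
\end{remark}

\begin{construction}[The approximate groups]
Let $(H_i,a_i)$, $i=1,2$, be copies of $(H,a)$. Put
\[
\Gamma_1:=H_1\times\langle a_2\rangle,\quad\Gamma_2:=\langle a_1\rangle\times H_2,\quad\Gamma_0:=\langle a_1\rangle\times\langle a_2\rangle,\quad\Gamma:=\Gamma_1*_{\Gamma_0}\Gamma_2.
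\]
For $\alpha\geq1$ let $\varphi\colon\Gamma\to\mathbb R$ be the homomorphism which equals $\psi$ on $H_1$ and $-\alpha\psi$ on $H_2$. Define
\[
\Lambda_\alpha:=\varphi^{-1}([-\alpha,\alpha]).
\]
Then $\Lambda_\alpha^2\subset\Lambda_\alpha\{e,a_2^{\pm1}\}$ and $\Gamma=\Lambda_\alpha\langle a_i\rangle$ for $i=1,2$. Since $a_1\in\Lambda_\alpha$, the pair $(\Lambda_\alpha,\Gamma)$ is an approximate group.
\end{construction}

\begin{construction}[The apogees]
Let $Y_1:=Y$, and let $Y_2$ be $Y$ with its metric multiplied by $\alpha$. Let $\ell_i$ be the unit speed parametrization of $\ell$ in $Y_i$, and put $o_i:=\ell_i(0)$. The group $\Gamma_i$ acts on $Y_i$ through $H_i$. Let $X_\alpha$ be the quotient of $(\Gamma\times_{\Gamma_1}Y_1)\sqcup(\Gamma\times_{\Gamma_2}Y_2)$ by the identifications
\[
[g,\ell_1(t)]\sim[g,\ell_2(t+\varphi(g))]\qquad(g\in\Gamma,\ t\in\mathbb R).
\]
Replacing $g$ by $ga_1^pa_2^q$ shifts the parameters on both sides by $p$, because $\varphi(a_1^pa_2^q)+\alpha q=p$. So we have made exactly one isometric gluing for each coset $g\Gamma_0$.

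Thus $X_\alpha$ is a tree of spaces over the Bass--Serre tree of $\Gamma$. Its \emph{pieces} are copies of $Y_1$ and $Y_2$, glued in pairs along lines. By Reshetnyak's gluing theorem \cite[II.11]{BrH} it is CAT$(-\kappa)$ for some $\kappa>0$, and the pieces are convex. It is proper, since the lines in a piece are locally finite and $\varepsilon_0$-separated.
\end{construction}

\begin{lemma}\label{Apogee}
The map $\iota\colon\Lambda_\alpha\to X_\alpha$, $g\mapsto[g,o_1]$, is a coarse equivalence.
\end{lemma}
\begin{proof}
We have $d([x,o_1],[x,o_2])=|\varphi(x)|$ for $x\in\Gamma$, and $d([x,o_i],[xs,o_i])=d(o_i,so_i)$ for $s\in\Gamma_i$. Writing $g\in\Gamma$ as a word in $\Gamma_1\cup\Gamma_2$ therefore bounds $d([x,o_1],[xg,o_1])$ uniformly over $x\in\Lambda_\alpha$. So $\iota$ is coarsely Lipschitz.

Every point of $X_\alpha$ is of the form $[g,y]$ with $y$ in a fixed compact subset of some $Y_i$. Since $a_{3-i}$ acts trivially on $Y_i$, we may take $g\in\Lambda_\alpha$. So $\iota$ is coarsely surjective. In the same way, every point on the line associated with $g\Gamma_0$ is within distance $1$ of $\iota(g\Gamma_0\cap\Lambda_\alpha)$.

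Suppose that $d(\iota x,\iota x')\leq R$. The geodesic from $\iota x$ to $\iota x'$ meets all lines associated with the edge path from $x\Gamma_0$ to $x'\Gamma_0$. This path thus has at most $R/\varepsilon_0+1$ edges. We obtain a sequence $x=x_0,\dots,x_k=x'$ in $\Lambda_\alpha$, with $k$ bounded in terms of $R$, such that each $x_{j-1}^{-1}x_j$ lies in some $\Gamma_i$ and moves $o_i$ by at most $R+2+2\alpha$. Also $|\varphi(x_{j-1}^{-1}x_j)|\leq2\alpha$. Only finitely many elements of $\Gamma_i$ satisfy both bounds. Hence $x^{-1}x'$ lies in a finite set depending only on $R$.
\end{proof}

\begin{lemma}[Recognizing pieces]\label{Pieces}
A compact subset $P\subset\partial X_\alpha$ without cut pairs lies in the boundary of a single piece.
\end{lemma}
\begin{proof}
Each line divides $X_\alpha$ into two closed convex halves, whose boundaries meet exactly in the endpoints of the line. So $P$ lies in the boundary of exactly one half. Orient the corresponding edge of the Bass--Serre tree towards this half. Along an infinite directed ray the halves would recede to infinity, and their boundaries would shrink to a point. As $P$ is infinite, there is no such ray. Hence all edges at some vertex are incoming, and $P$ lies in the boundary of the corresponding piece.
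\end{proof}

\begin{proof}[Proof of Theorem \ref{Flex}]
By Lemma \ref{Apogee}, $\Lambda_\alpha$ is hyperbolic with apogee $X_\alpha$. It is non-elementary, since Lemma \ref{NoFix} applies to every approximate subgroup commensurable to it.

(i) Boundaries of adjacent pieces share two points, and the union of the boundaries of all pieces is dense in $\partial X_\alpha$. This union is connected and remains so after removing a point. Hence the same is true of $\partial X_\alpha$.

Let $d:=\dim\partial X_\alpha$. It is finite by \cite[\S5.2]{CHT}, and $d\geq n-1$. If $d\geq2$, then $\partial X_\alpha$ contains a $d$-dimensional Cantor manifold \cite[Thm.~VI.8]{HW}, that is, a compact $d$-dimensional set which no subset of dimension at most $d-2$ disconnects. By Lemma \ref{Pieces} it lies in the boundary of a piece. So $d=n-1$ in all cases. The formula $\asdim\Lambda=\dim\partial\Lambda+1$ of \cite[Thm.~7.1]{CHT} gives $\asdim\Lambda_\alpha=n$.

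(ii) Let $q\colon X_\alpha\to X_\beta$ be a quasi-isometry. By Lemma \ref{Pieces}, applied to $q$ and a quasi-inverse, $\partial q$ induces a bijection between the boundaries of pieces. The boundaries of two distinct pieces meet only if the pieces are adjacent, and then they meet in the endpoints of the common line. So $q$ induces an isomorphism of Bass--Serre trees. By the Morse lemma it maps pieces and lines uniformly close to pieces and lines.

By Remark \ref{Pattern}, on each piece $q$ is close to a map which becomes an isometry of $Y$ once the rescalings are undone. The distance between these two maps is bounded in terms of $\alpha$, $\beta$ and the QI constants of $q$, since they have the same boundary values.

We now compare the scaling factors on the two sides of a line. If $q$ preserves the two types of pieces, we get $1=\beta/\alpha$. If it interchanges them, we get $\beta=1/\alpha$, and hence $\alpha=\beta=1$.

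(iii) Let $\alpha$ be irrational and suppose that the assertion fails. Then some group quasi-acts coboundedly on $X_\alpha$ with uniform constants. By the proof of (ii), it acts on the Bass--Serre tree and preserves the types of pieces.

Let $x_k$ be a sequence tending to infinity along a line $L$. Choose group elements $g_k$ which move $x_k$ into a fixed ball. Only finitely many lines meet any ball, so after passing to a subsequence all $g_k$ send $L$ to the same oriented line. For $l$ much larger than $k$, the element $g:=g_l^{-1}g_k$ preserves the oriented line $L$ and moves $x_k$ far along it.

On the two pieces containing $L$, the element $g$ is uniformly close to isometries $\sigma_1$ and $\sigma_2$. These translate along $L$ by non-zero amounts $t_1$ and $t_2$. The power $g^m$ is close to $\sigma_i^m$ uniformly in $m$, so $m(t_1-t_2)$ is bounded and $t_1=t_2$. But $t_1\in\mathbb Q$ and $t_2\in\alpha\mathbb Q$ by Remark \ref{Pattern}. This contradicts the irrationality of $\alpha$.
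\end{proof}

\end{document}
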